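# Tight Time Complexity of $(1+\varepsilon)$-Approximate $k$-means Clustering

Claude

*Autonomous unpublished manuscript*

## Abstract

Euclidean $k$-means has been known since 2007 to admit a $(1+\varepsilon)$-approximation in time $2^{\tilde O(k/\varepsilon)}\,\mathrm{poly}(n,d)$. We show that this is essentially optimal under standard assumptions. Under Gap-ETH, time $\min\{k,1/\varepsilon\}^{\Omega(k/\varepsilon)}$ is necessary for all $k\ge2$ and all sufficiently small $\varepsilon$. We also give an algorithm with running time $k^{O(k/\varepsilon)}\,\mathrm{poly}(n,d)$. The optimal exponent is therefore $\Theta((k/\varepsilon)\log k)$ whenever $k\le\varepsilon^{-O(1)}$, and is determined up to a factor $\log k$ in general. Under ETH alone, we obtain the exponent up to polylogarithmic factors. To our knowledge, the only earlier lower bound of comparable strength required a new hypothesis about vertex cover in expanders. Our lower bounds extend to Euclidean $k$-median.

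## 1 Introduction

The *$k$-means problem* asks for $k$ centers that minimize the total squared distance from $n$ points in $\mathbb R^d$ to their nearest centers. It is a standard formulation of clustering in statistics, data compression and machine learning. Although it is NP-hard already for $k=2$ [ADHP09], it can be approximated within a factor $1+\varepsilon$ in time $f(k,\varepsilon)\,\mathrm{poly}(n,d)$, however large the dimension.

The obstacle to using these approximation schemes is the function $f$, which is exponential in $k/\varepsilon$ for the best of them. Hardness in either parameter separately does not explain this product, since it leaves room for a running time such as $2^{O(k+1/\varepsilon)}$. We prove that the product is necessary.

### 1.1 Previous work on the time complexity of $k$-means

Inaba, Katoh and Imai [IKI94] observed that the mean of $O(1/\varepsilon)$ random points of a cluster is a near-optimal center for it. This led to schemes with $f=2^{(k/\varepsilon)^{O(1)}}$ [FKKR03, KSS10]. Feldman, Monemizadeh and Sohler [FMS07] reached $f=2^{\tilde O(k/\varepsilon)}$ using weak coresets, and the same bound was later obtained by $D^2$-sampling [BJK18]. The latter paper also proves a $2^{\tilde\Omega(k/\sqrt\varepsilon)}$ bound on the length of a list of candidate solutions that serves every partition of the input. That bound does not apply to general algorithms.

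For unbounded $k$, the problem is APX-hard by a reduction from vertex cover that maps each edge $ij$ to $e_i+e_j$ [ACKS15]. The work closest to ours is by Cohen-Addad, Karthik, Saulpic and Schwiegelshohn [CKSS26]. They prove a lower bound of $2^{(k/\varepsilon)^{1-o(1)}}$ under an assumption introduced for this purpose, the *Exponential Time for Expanders Hypothesis* (XXH), which concerns approximating vertex cover in near-perfect vertex expanders. Their result leaves open both a proof from a standard assumption and the exact order of the exponent.

Our starting point lies in a different model. Fernández, Woodruff and Yasuda [FWY19] proved that approximate kernel $k$-means requires $\Omega(nk/\varepsilon)$ kernel evaluations. Their instance is easy once it has been read, but we show that the mechanism behind it also gives hardness in running time.

### 1.2 Our contributions

Write
$$s(k,\varepsilon)=\frac k\varepsilon\,\log_2\min\{k,1/\varepsilon\}.$$

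Theorem 3.1 shows that under Gap-ETH, a $(1+\varepsilon)$-approximation for $k$-means requires time $2^{\Omega(s(k,\varepsilon))}$. The bound holds, with the same constant in the exponent, when $k$ is fixed, when $\varepsilon$ is fixed, and when the two vary together. Under ETH the exponent loses a polylogarithmic factor. Theorem 4.1 gives the same bounds for $k$-median once $k$ exceeds a constant.

Theorem 5.1 gives an algorithm whose exponent is $O((k/\varepsilon)\log k)$. It uses familiar sampling ideas, and its purpose is to keep any factor $\log(1/\varepsilon)$ out of the exponent. With it, the two exponents agree up to a constant factor for $k\le\varepsilon^{-O(1)}$.

| Bound | $f(k,\varepsilon)$ | Assumption | Source |
|---|---|---|---|
| Upper | $2^{\tilde O(k/\varepsilon)}$ | none | [FMS07] |
| Upper | $k^{O(k/\varepsilon)}$ | none | Theorem 5.1 |
| Lower | $2^{(k/\varepsilon)^{1-o(1)}}$ | XXH | [CKSS26] |
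| Lower | $2^{(k/\varepsilon)/\mathrm{polylog}(k/\varepsilon)}$ | ETH | Theorem 3.1 |
| Lower | $\min\{k,1/\varepsilon\}^{\Omega(k/\varepsilon)}$ | Gap-ETH | Theorem 3.1 |

### 1.3 Our techniques

We take the following idea from [FWY19]. For sparse $0/1$ vectors, the cost of a cluster is a fixed term minus a normalized sum of squared coordinate counts. Suppose that there are $k/\varepsilon$ coordinates and that each cluster is spread over $1/\varepsilon$ of them. The squared counts then make up a $\Theta(\varepsilon)$ fraction of the cost. For a small constant $c$, a $(1+c\varepsilon)$-approximation must therefore treat most of the $k/\varepsilon$ coordinates nearly optimally.

In [FWY19] the coordinates form $k$ independent blocks. Planting a hard problem in each block would give only about $k2^{1/\varepsilon}$ time. We instead let each coordinate *choose its cluster*, and we make the choices interact.

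Each coordinate stands for a group of $L=\Theta(\log\min\{k,1/\varepsilon\})$ Boolean variables. Such grouping is standard in slightly superexponential lower bounds [LMS18]. We hash each of the $2^L$ assignments of a group to one of the $k$ clusters, so that placing the group in a cluster selects an assignment. A clause becomes a light point that shares a coordinate with each of its groups. It increases a squared count when it joins one of those groups.

We must ensure that a clause can profit only by joining a group that satisfies it. Every point therefore carries the indicator vector of a *list* of permitted clusters, in $k$ extra coordinates. Random lists overlap very little, so these coordinates reward a cluster only for the points that share one list entry. Finally, one *anchor* point per cluster keeps all clusters heavy. Its weight is $\Theta(1/\varepsilon)$, which makes the normalization nearly constant while keeping the squared counts at a $\Theta(\varepsilon)$ fraction of the cost. The formula needs no expansion property.

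### 1.4 Open questions

When $k$ is superpolynomial in $1/\varepsilon$, our exponents differ by a factor $\log k/\log(1/\varepsilon)$. In particular, for constant $\varepsilon$ we do not decide between $2^{\Theta(k)}$ and $k^{\Theta(k)}$. We also leave open the exact exponent for $k$-median, and whether ETH suffices without the polylogarithmic loss.

### 1.5 Paper outline

Section 2 fixes notation and states the hypotheses. Section 3 proves the lower bound for $k$-means, and Section 4 extends it to $k$-median. Section 5 gives the algorithm.

## 2 Preliminaries

### 2.1 Notation

We write $[k]=\{1,\dots,k\}$ and use $\mathbf 1_S$ for the indicator vector of a set $S$. All norms are Euclidean. Randomized algorithms must succeed with probability at least $2/3$.

### 2.2 $k$-means clustering

We allow points to have positive rational weights $w_x$. Scaling the weights to integers and making copies gives an equivalent unweighted instance. A nonempty cluster $C$ has weight $w(C)=\sum_{x\in C}w_x$ and centroid $\mu_C$. For every $z$,
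$$\sum_{x\in C}w_x\|x-z\|^2=\sum_{x\in C}w_x\|x\|^2-\operatorname{gain}(C)+w(C)\|z-\mu_C\|^2, \tag{2.1}$$
where
$$\operatorname{gain}(C)=\frac{\big\|\sum_{x\in C}w_xx\big\|^2}{w(C)}.$$

A *clustering* $\mathcal C$ is a partition into at most $k$ nonempty clusters, and its gain is the sum of their gains. The optimal cost is
$$\mathrm{OPT}=\sum_xw_x\|x\|^2-\max_{\mathcal C}\operatorname{gain}(\mathcal C).$$

### 2.3 Complexity hypotheses

An instance of Gap-3SAT$(\gamma,D)$ is a 3-CNF formula on $N$ variables, each occurring in at least one and at most $D$ clauses. The task is to distinguish satisfiable formulas from *$\gamma$-unsatisfiable* ones, in which every assignment violates at least a $\gamma$ fraction of the clauses.

**Hypothesis 2.1 (Gap-ETH [Din16, MR17]).** There are constants $\gamma,\sigma\in(0,1)$ and $D$ such that no randomized algorithm solves Gap-3SAT$(\gamma,D)$ in time $O(2^{\sigma N})$.

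The usual formulation has $O(N)$ clauses. The bound on occurrences follows from it by the expander replacement of [PY91].

ETH, which we also take in its randomized form, asserts that exact 3SAT requires time $2^{\Omega(N)}$. We use two known facts.

**Fact 2.2 ([IPZ01, Din07, PY91]).** Under ETH, there are constants $\gamma,D,K$ such that Gap-3SAT$(\gamma,D)$ cannot be solved in time $O(2^{N/\log^KN})$.

**Fact 2.3 ([PY91]).** For all $\gamma,D$ there are constants $\gamma',\Delta>0$ and a polynomial-time reduction with the following property. It maps a Gap-3SAT$(\gamma,D)$ instance to an integer $t$ and a graph of maximum degree at most $\Delta$ on $\nu=O(N)$ vertices. The maximum cut is at least $t$ if the formula is satisfiable, and at most $t-\gamma'\nu$ if it is $\gamma$-unsatisfiable.

A *regime* is a set of pairs $(k,\varepsilon)$ with $k\ge2$ such that, for every large $N$, a member with $N\le s(k,\varepsilon)\le4N$ can be computed in time $\mathrm{poly}(N)$. Examples are any fixed $k$ with $\varepsilon\to0$, any fixed $\varepsilon\le 1/2$ with $k\to\infty$, and $\varepsilon=1/k$.

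## 3 Lower bound for $k$-means clustering

**Theorem 3.1 (Time lower bound for $k$-means).** Assume Gap-ETH. There are constants $c,\varepsilon_0>0$ such that, in every regime with $\varepsilon\le\varepsilon_0$, no randomized algorithm computes a $(1+\varepsilon)$-approximate $k$-means solution in time $2^{c\,s(k,\varepsilon)}\,\mathrm{poly}(n,d)$.

Under ETH, the same holds for time $2^{s/\log^{K'}s}\,\mathrm{poly}(n,d)$, where $s=s(k,\varepsilon)$ and $K'$ is a constant.

The theorem follows from an unconditional reduction.

**Theorem 3.2 (Reduction).** For all $\gamma,D$ there are constants $c_1,\varepsilon_0>0$ and a randomized algorithm with the following guarantee. Its input is $k\ge2$, $\varepsilon\in(0,\varepsilon_0]$, and a Gap-3SAT$(\gamma,D)$ instance with at most $c_1s(k,\varepsilon)$ variables. In time $\mathrm{poly}(k/\varepsilon)$ it outputs a threshold $\tau$ and a multiset of $O(s(k,\varepsilon))$ integer points in dimension $O(k/\varepsilon)$. With probability at least $9/10$:

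- if the formula is satisfiable, then $\mathrm{OPT}\le\tau$;
- if it is $\gamma$-unsatisfiable, then $\mathrm{OPT}>(1+\varepsilon)\tau$.

### 3.1 A bounded number of clusters

Our main construction needs $k$ to exceed a constant. For smaller $k$, we encode Max-Cut directly.

**Lemma 3.3.** Given a graph with $\nu$ vertices, $e$ edges, maximum degree at most $\Delta$ and maximum cut $\mathrm{MC}$, one can construct $2\nu$ points in $\{0,\pm1\}^{O(\Delta\nu)}$ whose optimal $2$-means cost is $2\Delta\nu-2P/\nu$, where $P=\Delta\nu-2e+4\,\mathrm{MC}$.

*Proof.* Orient the edges. Let $x_v$ be the signed incidence vector of $v$, extended by $\Delta-\deg(v)$ private coordinates equal to $1$. The points are $\pm x_v$. Each has squared norm $\Delta$, and they sum to zero.

Put $p(\sigma)=\|\sum_v\sigma_vx_v\|^2$. The Gram matrix of the $x_v$ is $\Delta I$ minus the adjacency matrix. Hence $p(\sigma)\le2\Delta\|\sigma\|^2$, and the maximum of $p$ on $\{\pm1\}^\nu$ is $P\ge\Delta\nu$.

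A single cluster has gain zero. Consider two clusters of sizes $(1-y)\nu$ and $(1+y)\nu$, where $0\le y<1$. The smaller one sums to $\sum_v\sigma_vx_v$ for some $\sigma\in\{0,\pm1\}^\nu$ with at least $y\nu$ zeros. The total gain is
$$\frac{2p(\sigma)}{\nu(1-y^2)}.$$

We claim that $p(\sigma)\le P(1-y^2)$. Replacing the zeros by random signs shows that $p(\sigma)\le P-\Delta\nu y$, which proves the claim when $y\le\Delta\nu/P$. Otherwise $P(1+y)>2\Delta\nu$, and the claim follows from $p(\sigma)\le2\Delta\nu(1-y)$.

The gain is therefore at most $2P/\nu$. The clusters $\{\sigma_vx_v\}_v$ and $\{-\sigma_vx_v\}_v$ attain this value when $\sigma\in\{\pm1\}^\nu$ maximizes $p$. ∎

### 3.2 Main lower bound

#### 3.2.1 The construction

Fix the constants
$$\omega=\frac1{\lceil12D^2/\gamma\rceil},\qquad \eta=\frac{\gamma\omega}{576},\qquad \theta=\frac{\eta^2}{74}.$$

The construction depends on $k$ and on an integer $h$, which will be $\Theta(\varepsilon^{-1/2})$. Set
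$$m=\lfloor\eta h^2/3\rfloor,\qquad G=km,\qquad W=12h^2,$$
$$L=\left\lfloor\tfrac1{16}\log_2\min\{k,m\}\right\rfloor,\qquad T=2^L,\qquad \beta=\omega/L.$$
We assume throughout that $k,m\ge k_0$ for a sufficiently large constant $k_0=k_0(\gamma,D)$. In particular $L\ge1$ and $T\le\min\{k,m\}^{1/16}\le h^2$.

Take a formula with at most $GL$ variables. After replacing it by disjoint copies of itself, we may assume $GL/2\le N\le GL$. Its number $M$ of clauses then satisfies $GL/6\le M\le DGL$.

Divide the variables into $G$ possibly empty groups of at most $L$ variables each. A *label* $\ell\in\{0,1\}^L$ for a group assigns values to its variables, with unused bits ignored. A pair $(g,\ell)$ *satisfies* a clause if this assignment to group $g$ makes one of its literals true.

**Definition 3.4 (Hard instance).** Choose a uniformly random function $\phi:[G]\times\{0,1\}^L\to[k]$. Each point $x$ has a *list* $E(x)\subseteq[k]$ and a set of groups $\Gamma(x)\subseteq[G]$, and is located at
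$$x=\big(\mathbf 1_{E(x)},\ h\mathbf 1_{\Gamma(x)}\big)\in\mathbb R^k\times\mathbb R^G.$$
There are three kinds of points.

1. For each $i\in[k]$, an *anchor* of weight $W$, with $E=\{i\}$ and $\Gamma=\emptyset$.
2. For each $g\in[G]$, a *group point* of weight $1$, with $E=\{\phi(g,\ell):\ell\in\{0,1\}^L\}$ and $\Gamma=\{g\}$.
3. For each clause $\kappa$, a *clause point* of weight $\beta$. Here $\Gamma(\kappa)$ consists of the groups containing its variables, and
$$E(\kappa)=\{\phi(g,\ell):g\in\Gamma(\kappa),\ (g,\ell)\text{ satisfies }\kappa\}.$$

We record some immediate bounds. Every point has $|E(x)|\le3T$, $|\Gamma(x)|\le3$ and $\|x\|^2\le6h^2$. The clause points meeting a given group have total weight at most $\beta DL=\omega D\le1$. Hence
$$\sum_{x:\,g\in\Gamma(x)}w_x\le2\qquad\text{for every }g. \tag{3.1}$$
The non-anchor points have total weight $G+\beta M\le2G$. Since $m\ge\eta h^2/6$, the total weight $Z$ satisfies
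$$Z=kW+G+\beta M\le74G/\eta. \tag{3.2}$$

#### 3.2.2 Proof overview

For a cluster $C$, let $n_i(C)$ be the weight of its points with $i\in E(x)$. Let $r_g(C)$ be the weight of its points with $g\in\Gamma(x)$. Then $\operatorname{gain}(C)=A(C)+B(C)$, where
$$A(C)=\frac1{w(C)}\sum_{i}n_i(C)^2,\qquad B(C)=\frac{h^2}{w(C)}\sum_gr_g(C)^2.$$

We compare every clustering with the value
$$H=Z+\frac{G+2\beta M}{12}.$$
A satisfying assignment gives gain at least $H-\eta G$. In the other direction, we show that violating the lists loses more in $A$ than it can earn in $B$. When the lists are respected, $B$ essentially counts satisfied clauses. This bounds the gain by $H-2\eta G$ for a $\gamma$-unsatisfiable formula.

### 3.3 Cost computations

#### 3.3.1 The gain of a satisfying assignment

**Lemma 3.5.** If the formula is satisfiable, then with probability at least $19/20$ some clustering has gain at least $H-\eta G$.

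*Proof.* Fix labels $(\ell_g)$ of a satisfying assignment, independently of $\phi$. Assign each clause to one group $g$ such that $(g,\ell_g)$ satisfies it. Let $y_g\in[1,2]$ be the total weight of group point $g$ and its assigned clause points. Put these points in cluster $\phi(g,\ell_g)$, and put anchor $i$ in cluster $i$.

Every point of cluster $i$ has $i$ in its list. Hence $A(C)\ge w(C)$ for every cluster, and $\sum_CA(C)\ge Z$.

Let $u_g$ be the non-anchor weight in the cluster of $g$. The values $\phi(g,\ell_g)$ are independent and uniform, so $\mathbb E u_g\le2+2G/k\le4m$. By Markov's inequality, $\sum_gy_g^2u_g\le320Gm$ with probability at least $19/20$. We also have $\sum_gy_g^2\ge\sum_g(2y_g-1)=G+2\beta M$. Therefore
$$\sum_CB(C)\ge\sum_g\frac{h^2y_g^2}{W+u_g}\ge\frac1{12}\sum_gy_g^2\Big(1-\frac{u_g}W\Big)\ge\frac{G+2\beta M}{12}-\frac{320Gm}{144h^2}.$$
The subtracted term is at most $\eta G$, because $m\le\eta h^2/3$. ∎

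#### 3.3.2 The gain of a single cluster

Call a clause $\kappa$ *spoiled* if $\phi$ is not injective on $\Gamma(\kappa)\times\{0,1\}^L$.

**Lemma 3.6 (Lists overlap little).** With probability at least $19/20$, both of the following hold.

(a) For all $i\ne j$, the points with $\{i,j\}\subseteq E(x)$ have total weight at most $\lambda:=36+300DT^3m/\sqrt k$.

(b) At most $\gamma M/6$ clauses are spoiled.

*Proof.* Fix $i\ne j$. No anchor lists both. There are at most $G+M\le2DTG$ other points, and each lists both with probability at most $(3T/k)^2$. The expected number of points listing both is thus at most $\xi:=18DT^3m/k$.

Points with pairwise disjoint sets $\Gamma(x)$ have independent lists. Put $t=\lceil6+e\xi\sqrt k\rceil$. The probability that some $t$ points with pairwise disjoint sets $\Gamma(x)$ all list both $i$ and $j$ is at most
$$\xi^t/t!\le(e\xi/t)^t\le k^{-3}.$$
With probability at least $1-1/k$, this happens for no pair $i,j$.

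In that event, among the points listing $i$ and $j$, take a maximal family with pairwise disjoint sets $\Gamma(x)$. It meets at most $3(t-1)$ groups, and every point listing $i$ and $j$ meets one of them. By (3.1), these points have total weight at most $6(t-1)\le\lambda$.

A clause is spoiled with probability at most $\binom{3T}2/k\le5T^2/k$. So (b) fails with probability at most $30T^2/(\gamma k)$. Since $T\le k^{1/16}$, the two failure probabilities sum to at most $1/20$ for large $k_0$. ∎

**Lemma 3.7 (Only one list entry counts).** If (a) holds, every cluster satisfies
$$A(C)\le\max_in_i(C)+\theta\,w(C)+\eta m.$$

*Proof.* Write $w=w(C)$ and $n_i=n_i(C)$, so that $\sum_in_i\le3Tw$. Let $I=\{i:n_i>\theta w/(3T)\}$. Then $|I|\le9T^2/\theta$ and $\sum_{i\notin I}n_i^2\le\theta w^2$.

Every integer $a\ge0$ satisfies $a\le1+\binom a2$. Applying this to $a=|E(x)\cap I|$ and using (a) gives
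$$\sum_{i\in I}n_i=\sum_{x\in C}w_x|E(x)\cap I|\le w+\binom{|I|}2\lambda .$$
Since $\max_in_i\le w$, it follows that
$$A(C)\le\max_in_i+\theta w+41\lambda T^4/\theta^2.$$
Finally, $\lambda T^4/m\le36m^{-3/4}+300Dk^{-1/16}$, which is at most $\eta\theta^2/41$ for large $k_0$. ∎

#### 3.3.3 Summing over $k$ clusters

**Lemma 3.8.** Suppose that (a) and (b) hold and that the formula is $\gamma$-unsatisfiable. If exactly $f$ clusters of a clustering $\mathcal C$ contain no anchor, then
$$\operatorname{gain}(\mathcal C)\le H-2\eta G-fW/2.$$

*Proof.* Give each cluster a *name*, namely an index $i$ maximizing $n_i(C)$. Call a point *stray* if the name of its cluster is not in its list. Let $a$ be the number of stray anchors, let $X'$ be the weight of the other stray points, and put $X=aW+X'$.

The $k-a$ non-stray anchors lie in clusters with different names, and hence in different clusters. Thus $f\le a$.

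**The list coordinates.** We have $\sum_C\max_in_i(C)=Z-X$. Lemma 3.7 and (3.2) give
$$\sum_CA(C)\le Z-X+\theta Z+k\eta m\le Z-X+2\eta G. \tag{3.3}$$

**The group coordinates.** By (3.1) and $|\Gamma(x)|\le3$, every cluster has $B(C)\le6h^2=W/2$. A cluster containing an anchor has weight at least $W$, and so also satisfies $B(C)\le\frac1{12}\sum_gr_g(C)^2$.

Let $J$ count the pairs $(\kappa,g)$ such that $g\in\Gamma(\kappa)$ and clause point $\kappa$ shares a cluster with group point $g$. For each $g$, the clause points meeting it have total weight at most $\omega D$. Expanding the squares gives
$$\sum_C\sum_gr_g(C)^2\le G+2\beta J+\omega^2D^2G.$$
Consequently,
$$\sum_CB(C)\le\frac{aW}2+\frac{G+2\beta J+\omega^2D^2G}{12}. \tag{3.4}$$

**Decoding an assignment.** For each non-stray group point $g$, choose a label $\ell_g$ such that $\phi(g,\ell_g)$ is the name of its cluster. Label the other groups arbitrarily. We divide the pairs counted by $J$ into three classes.

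- *Pairs with a stray member.* A stray group point contributes at most $\beta DL\le1$ to $\beta J$, and a stray clause point contributes at most $3\beta$. The total is at most $3X'$.
- *Pairs with a spoiled clause.* By (b), there are at most $\gamma M/2$ of these.
- *All other pairs $(\kappa,g)$.* The name of their cluster is $\phi(g,\ell_g)$. As $\kappa$ is not stray, the name also equals $\phi(g',\ell')$ for some $(g',\ell')$ satisfying $\kappa$. As $\kappa$ is not spoiled, $(g',\ell')=(g,\ell_g)$. So our assignment satisfies $\kappa$, and injectivity also shows that $\kappa$ is in only one such pair. There are at most $(1-\gamma)M$ of these pairs.

Hence $2\beta J\le6X'+2\beta M-\gamma\beta M$.

**Combining the bounds.** We have $\beta M\ge\omega G/6$ and $\omega D^2\le\gamma/12$. Therefore
$$\gamma\beta M-\omega^2D^2G\ge\gamma\omega G/12=48\eta G.$$
Substituting into (3.4),
$$\sum_CB(C)\le\frac{G+2\beta M}{12}-4\eta G+\frac X2.$$
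Adding (3.3) gives $\operatorname{gain}(\mathcal C)\le H-2\eta G-X/2$. The lemma follows because $X\ge aW\ge fW$. ∎

### 3.4 Hardness

*Proof of Theorem 3.2.* Suppose first that $k\ge k_0$. Take $h=\lfloor\sqrt{\eta/(13\varepsilon)}\rfloor$. For small enough $\varepsilon_0$ we have $m\ge k_0$ and $m=\Theta(1/\varepsilon)$, and so $GL=\Theta(s(k,\varepsilon))$. Choose $c_1$ so that $c_1s(k,\varepsilon)\le GL$.

Build the instance of Definition 3.4 and set
$$\tau=\sum_xw_x\|x\|^2-H+\eta G.$$
By Lemmas 3.5, 3.6 and 3.8, with probability at least $9/10$, a satisfiable formula gives $\mathrm{OPT}\le\tau$ and a $\gamma$-unsatisfiable formula gives $\mathrm{OPT}\ge\tau+\eta G$.

The anchors contribute $kW$ to $\sum_xw_x\|x\|^2$, and the other points contribute at most $12h^2G$. Since $H\ge kW+G$, we get $\tau\le12h^2G$. Thus $\varepsilon\tau<\eta G$, as required. Multiplying the weights by $L/\omega$ makes them integers, and gives $ZL/\omega=O(GL)$ points in dimension $k+G=O(k/\varepsilon)$.

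Now let $2\le k<k_0$, so that $s(k,\varepsilon)=O(1/\varepsilon)$. Apply Fact 2.3 and Lemma 3.3. Add $k-2$ points at squared distance more than $4\Delta\nu$ from each other and from all the remaining points. A cluster containing a new point and any other point costs more than $2\Delta\nu$, so the new points are singletons in an optimal clustering.

Let $\tau$ be the cost in Lemma 3.3 with $t$ in place of $\mathrm{MC}$. A satisfiable formula gives $\mathrm{OPT}\le\tau$. A $\gamma$-unsatisfiable one gives $\tau+8\gamma'\le\mathrm{OPT}\le2\Delta\nu$. Since $\nu=O(c_1/\varepsilon)$, decreasing $c_1$ ensures that $\varepsilon\tau<8\gamma'$ in this case. ∎

*Proof of Theorem 3.1.* Given a formula on $N$ variables, find a pair $(k,\varepsilon)$ in the regime with $\lceil N/c_1\rceil\le s(k,\varepsilon)\le4\lceil N/c_1\rceil$. Apply Theorem 3.2 and run the assumed algorithm three times. Accept if some run returns a solution of cost at most $(1+\varepsilon)\tau$.

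This solves Gap-3SAT with probability at least $2/3$ in time $2^{4cN/c_1}\,\mathrm{poly}(N)$. That contradicts Gap-ETH when $c<\sigma c_1/4$. The ETH statement follows in the same way from Fact 2.2, with $K'=K+1$. ∎

## 4 Extension to $k$-median

In Euclidean $k$-median, the centers are again arbitrary points of $\mathbb R^d$, but the distances are not squared.

**Theorem 4.1 (Time lower bound for $k$-median).** There is a constant $k_0$ such that Theorem 3.1 holds for Euclidean $k$-median in every regime with $k\ge k_0$.

*Proof.* We pad the points of Definition 3.4 to a common norm $R=7h$, which makes the square root almost linear. Define
$$y(x,z)=2\langle x,z\rangle-\|z\|^2,\qquad \Phi=\min_{z_1,\dots,z_k}\sum_xw_x\min_j\sqrt{R^2-y(x,z_j)}.$$
Note that $y(x,z)\le\|x\|^2\le6h^2$ for every $z$. Also, $\max_z\sum_{x\in C}w_xy(x,z)=\operatorname{gain}(C)$.

**Padding.** Let $q$ be the least multiple of $L/\omega$ that is at least $16R^2/(\eta m)$. Replace each $x$ by $qw_x$ points $(x,p)$. Each of these has its own block of $R^2-\|x\|^2$ new coordinates, and $p$ is the indicator vector of that block. Let $\mathrm{MED}$ be the optimal $k$-median cost of the resulting instance. Centers of the form $(z,0)$ show that $\mathrm{MED}\le q\Phi$.

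Conversely, consider a center $(z,z')$, and let $v$ be a unit vector parallel to $z'$. Its squared distance from $(x,p)$ is at least $R^2-y(x,z)-\langle p,v\rangle^2$. Since $R^2-y(x,z)\ge R^2/4$, the distance is at least
$$\sqrt{R^2-y(x,z)}-2\langle p,v\rangle^2/R.$$
The vectors $p$ are orthogonal and have norm at most $R$, so $\sum_p\langle p,v\rangle^2\le R^2$ for each center. Hence
$$q\Phi\ \ge\ \mathrm{MED}\ \ge\ q\Phi-2kR\ \ge\ q\Big(\Phi-\frac{\eta G}{8R}\Big). \tag{4.1}$$

**Satisfiable formulas.** We have $\sqrt{R^2-y}\le R-y/(2R)$. So with probability at least $19/20$, Lemma 3.5 gives
$$\Phi\le\tau':=ZR-\frac{H-\eta G}{2R}.$$

**Unsatisfiable formulas.** Assume (a) and (b) of Lemma 3.6. Take a clustering $\mathcal C$ and centers $z_C$ attaining $\Phi$, and write $y_x=y(x,z_C)$ for $x\in C$. By stationarity, $z_C$ is the average of $C$ with weights proportional to $w_x/\sqrt{R^2-y_x}$. It lies in the convex hull of $C$, and all coordinates are nonnegative, so $|y_x|\le6h^2$. The factors $\sqrt{R^2-y_x}$ thus differ by a ratio less than $2$, and $0\le z_C\le2\mu_C$ coordinatewise.

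By (3.1), every point $x$ has $\langle x,\mu_C\rangle\le3T+6h^2/w(C)$. Since $\|z_C\|^2\le\max_{x\in C}\langle x,z_C\rangle$, we obtain
$$|y_x|\le12T+24h^2/w(C).$$
If $C$ contains an anchor, then $y_x^2\le576T^2$. Otherwise, combining the two bounds on $|y_x|$ gives $y_x^2\le576T^2+288h^4/w(C)$. If $f$ clusters have no anchor, then
$$\frac1{R^2}\sum_xw_xy_x^2\le\frac{12T^2Z}{h^2}+6h^2f\le\frac{\eta G}4+\frac{fW}2 .$$
The last step uses (3.2), $T^2\le h^{1/4}$, and a large enough $k_0$.

We now apply the inequality $\sqrt{1-u}\ge1-u/2-u^2/2$, valid for $u\le1$, followed by Lemma 3.8:
$$2R(ZR-\Phi)\le\operatorname{gain}(\mathcal C)+\frac{\eta G}4+\frac{fW}2\le H-\frac74\eta G.$$
Thus $\Phi\ge\tau'+3\eta G/(8R)$, and (4.1) gives $\mathrm{MED}\ge q\big(\tau'+\eta G/(4R)\big)$.

Since $\tau'\le ZR\le74GR/\eta$, the two cases differ by a factor of at least $1+\eta^2/(296R^2)$. Choose $h=\Theta(\varepsilon^{-1/2})$ so that this exceeds $1+2\varepsilon$. The instance has size $\mathrm{poly}(k/\varepsilon)$, and the proof of Theorem 3.1 applies. ∎

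## 5 A matching algorithm

**Theorem 5.1 (Time upper bound for $k$-means).** For $k\ge2$ and $\varepsilon\in(0,1)$, a randomized algorithm computes a $(1+\varepsilon)$-approximate $k$-means solution in time $k^{O(k/\varepsilon)}\,\mathrm{poly}(n,d)$.

### 5.1 Proof overview

As in [IKI94, FMS07, BJK18], we estimate the optimal centroids from a sample. We use a single importance sample of $O(k/\varepsilon)$ points for all the clusters. Guessing the cluster of each sampled point then costs $k^{O(k/\varepsilon)}$, and the remaining guesses are cheaper.

### 5.2 Estimating the centroids

*Proof of Theorem 5.1.* In polynomial time, compute a set $S$ of at most $k$ centers with cost $V\le\alpha\,\mathrm{OPT}$, where $\alpha$ is an absolute constant [KMN+04]. If $V=0$, return $S$. Otherwise let $a(x)$ be the center of $S$ nearest to $x$, and let $n_a$ be the number of points assigned to $a$.

For the analysis, fix an optimal solution with clusters $C_j$ and centroids $\mu_j$, in which every point belongs to a nearest centroid. Let $b_j\in S$ be nearest to $\mu_j$, and put $\rho_a=\min_j\|a-\mu_j\|$. The triangle inequality gives
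$$\sum_an_a\rho_a^2\le2V+2\,\mathrm{OPT}\le4V.$$
So the integers $t_a=\lceil kn_a\rho_a^2/V\rceil$ lie in $\{0,\dots,4k\}$ and sum to at most $5k$. Define
$$\psi(x)=\|x-a(x)\|^2+\frac{t_{a(x)}V}{k\,n_{a(x)}},\qquad \pi(x)=\frac{\psi(x)}{\sum_{x'}\psi(x')}.$$
Then $\psi(x)\ge\|x-a(x)\|^2+\rho_{a(x)}^2$ and $\sum_x\psi(x)\le6V$.

For $x\in C_j$, we have
$$\|x-b_j\|\le\|x-\mu_j\|+\|\mu_j-a(x)\|\le2\|x-\mu_j\|+\|x-a(x)\|\le3\|x-a(x)\|+2\rho_{a(x)}.$$
By Cauchy–Schwarz,
$$\|x-b_j\|^2\le13\psi(x)\le78V\pi(x). \tag{5.1}$$

Let $\delta=\varepsilon/(500\alpha)$ and $r=\lceil k/\delta\rceil$. Draw $x_1,\dots,x_r$ independently from $\pi$. Let $\nu_j$ be the least power of $1+\delta$ that is at least $|C_j|$, and set
$$Y_j=\frac1r\sum_{i:\,x_i\in C_j}\frac{x_i-b_j}{\pi(x_i)},\qquad z_j=b_j+\frac{Y_j}{\nu_j}.$$
By (5.1), any $x\in C_j$ with $\pi(x)=0$ equals $b_j$. Hence $\mathbb EY_j=|C_j|(\mu_j-b_j)$. The same inequality gives $\mathbb E\|Y_j-\mathbb EY_j\|^2\le78V|C_j|/r$. Adding the variance and the squared bias,
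$$|C_j|\,\mathbb E\|z_j-\mu_j\|^2\le\frac{78V}r+\delta^2|C_j|\,\|\mu_j-b_j\|^2\le\frac{78V}r+\delta^2\sum_{x\in C_j}\|x-b_j\|^2.$$
The sum of these bounds over $j$ is at most $78V(\delta+\delta^2)\le\varepsilon\,\mathrm{OPT}/3$. By (2.1) and Markov's inequality, the centers $z_j$ have cost at most $(1+\varepsilon)\mathrm{OPT}$ with probability at least $2/3$.

The algorithm enumerates everything it does not know. It tries all of the at most $(4k+1)^k$ vectors $(t_a)$, drawing a sample for each. For each sample, it tries all $k^r$ assignments of the sampled points to clusters, all of the at most $k^k$ choices of $(b_j)$, and all $O(\delta^{-1}\ln n)^k$ choices of $(\nu_j)$. It returns the cheapest set of centers found.

Since $(\ln n)^k\le k!\,n$ and $\delta^{-k}\le2^{k/\delta}$, the running time is $k^{O(k/\varepsilon)}\,\mathrm{poly}(n,d)$. ∎
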